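\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\defstyle}[1]{\textbf{#1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\NN}{\mathbf N}
\newcommand{\cF}{\mathcal F}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ind}[1]{1_{\{#1\}}}
\DeclareMathOperator{\ave}{ave}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Indistinguishability of Large Critical Clusters on Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lyons--Schramm indistinguishability theorem says nothing at the critical point, where clusters are finite and the large ones look one-ended. We prove its critical counterpart on unimodular transitive graphs. Whichever invariant property is used to select large critical clusters, provided that it is not exponentially unlikely, the selected cluster has the same local limit. This limit is one-ended, unimodular and ergodic. Almost surely, invasion percolation from every vertex has this limit too, so the trees of the wired minimal spanning forest cannot be told apart by the local statistics of their invasions. No planarity, mean-field or scaling hypothesis is used.

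These results come from a uniqueness theorem, valid also without unimodularity, for the $\sigma$-finite Gibbs measures of critical percolation that carry an infinite cluster. The main tool is a new inequality for arbitrary finite graphs. It shows that connection probabilities satisfy the domination principle of potential theory, up to a universal constant.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020).} 60K35, 82B43, 37A20, 60B99.

\smallskip
\noindent\textbf{Keywords.} Indistinguishability, critical percolation, invasion percolation, minimal spanning forest, incipient infinite cluster, unimodularity, domination principle.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Indistinguishability at the Critical Point}

Lyons and Schramm~\cite{LS} proved that no invariant property separates the infinite clusters of Bernoulli percolation on a unimodular transitive graph. Their proof joins two clusters by an edge and then uses transience. For one-ended objects neither step is available, and the proofs rely instead on an exact description of the path to infinity. This path is a loop-erased random walk in the wired uniform spanning forest~\cite{HN}, and a Markov chain in the coalescing models of Baccelli and Khezeli~\cite{BK}. It is also shown in~\cite{BK} that, for any one-ended forest, the whole difficulty lies in the tail properties.

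Critical percolation produces one-ended objects with no such description. Seen from a typical vertex, a large critical cluster has a single route to its bulk. This route must avoid the closed edges around everything it has left behind, so it has unbounded memory. Conceivably the memory could persist, and critical clusters could come in several species with different local statistics; for instance, one species for each coordinate axis of $\mathbb Z^3$. We prove that this never happens.

\subsection{Models of Interest}
\label{intro:models}

Let $G=(V,E)$ be an infinite, connected, locally finite, transitive graph with a root $o$. Let $\PP_p$ be Bernoulli bond percolation on $\Omega:=\{0,1\}^E$, let $C(x)$ be the cluster of $x$, and put
\[
\theta(p):=\PP_p[o\con\infty],\qquad \chi(p):=\EE_p|C(o)|,\qquad \PP:=\PP_{p_c}.
\]
\emph{We assume throughout that $\theta(p_c)=0$.} By~\cite{OAI}, this holds whenever $p_c<1$.

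Fix a closed transitive group $\Gamma$ of automorphisms of $G$. The \defstyle{unimodular case} is the case where $\Gamma$ is unimodular; e.g., a group acting on one of its Cayley graphs. As in~\cite{HN,BK}, a \defstyle{component-property} is a $\Gamma$-invariant Borel set $A\subseteq\Omega\times V$ such that $(\omega,x)\in A$ and $y\in C(x)$ imply $(\omega,y)\in A$. We identify $A$ with the event $\{(\omega,o)\in A\}$.

The second model is \defstyle{invasion percolation}. Give the edges i.i.d.\ uniform labels $U(e)\in[0,1]$ and let $\omega:=\{e:U(e)\le p_c\}$. Put $I_1:=\{o\}$, and obtain $I_{n+1}$ by adding to $I_n$ the outer endpoint of the edge of least label that leaves $I_n$. The edges chosen in this way, from all starting vertices, form the wired minimal spanning forest (WMSF); see~\cite{LPS}.

\subsection{Main Results}

\subsubsection{Indistinguishability of Large Critical Clusters}

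\begin{theorem}[Indistinguishability at Criticality]
\label{thm:main}
In the unimodular case, there is a probability measure $\nu$ on $\Omega$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item \label{main:conv} If $A_n\subseteq\{|C(o)|\ge n\}$ are any component-properties with $\frac1n\log\PP[A_n]\to0$, then $\PP[\,\cdot\mid A_n]$ converges weakly to $\nu$.
\item \label{main:erg} Under $\nu$, the cluster $C(o)$ is infinite, one-ended and unimodular, and every component-property has probability $0$ or $1$.
\end{enumerate}
\end{theorem}

The choice $A_n=\{|C(o)|\ge n\}$ is allowed. Indeed, this event is found by an exploration that reveals $n-1$ open edges, so its probability is at least $\theta(p)(p_c/p)^n$ for every $p>p_c$. The condition on $\PP[A_n]$ cannot be relaxed to an exponential lower bound, as the property of being a geodesic path with $n$ vertices shows.

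Part~\ref{main:conv} follows from a law of large numbers inside each cluster. A function on $\Omega$ is \defstyle{local} if it depends on finitely many edges. For a finite set $I\subseteq V$, let $\ave(f,I)$ be the average over $x\in I$ of $f$ recentred at $x$ (see Subsection~\ref{subsec:unimodular}).

\begin{theorem}[Local Statistics of Large Clusters]
\label{thm:lln}
In the unimodular case, for every local $f$ and every $\epsilon>0$, there are $c,C>0$ such that, for all $n$,
\[
\PP\big[\,|C(o)|\ge n,\ |\ave(f,C(o))-\nu(f)|>\epsilon\,\big]\le Ce^{-cn}.
\]
\end{theorem}

On Euclidean lattices, the pattern theorem of Madras~\cite{Mad} shows that admissible patterns occur with positive frequency in most large clusters, but not that the frequencies converge. J\'arai~\cite{Jar1} identified the local limit of several kinds of large clusters in the plane. For a law of large numbers in the mean-field regime, see~\cite{RW}.

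\subsubsection{Invasion Percolation and the Wired Minimal Spanning Forest}

\begin{theorem}[Local Statistics of the Invasion]
\label{thm:invasion}
In the unimodular case, almost surely, $\ave(f,I_n)\to\nu(f)$ for every local function $f$.
\end{theorem}

Convergence in distribution, as seen from a distant invaded vertex, was proved on $\mathbb Z^2$ in~\cite{Jar2}; see~\cite{AGHS} for regular trees. Invasions started in the same tree of the WMSF differ by finitely many vertices~\cite{LPS}, so the limits of these averages are properties of the tree. Theorem~\ref{thm:invasion} shows that none of them distinguishes the trees. Lyons, Peres and Schramm~\cite[Conjecture~6.11]{LPS} conjectured that no invariant property does. We do not prove that conjecture; see Problem~\ref{prob:wmsf}.

\subsubsection{Uniqueness of the Incipient Measure}

\begin{definition}[Incipient Measure]
\label{def:incipient}
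An \defstyle{incipient measure} is a Borel measure $M$ on $\Omega$ such that:
\begin{enumerate}[label=(\roman*)]
\item $M$-almost every configuration has an infinite cluster, and $h_M(x):=M[x\con\infty]$ is finite for all $x\in V$.
\item \label{def:gibbs} For every edge $e$, $M$ is the product of the Bernoulli($p_c$) law of $\omega(e)$ and a measure on $\{0,1\}^{E\setminus\{e\}}$.
\end{enumerate}
It is \defstyle{normalized} if $h_M\equiv1$. No invariance is assumed.
\end{definition}

\begin{theorem}[Uniqueness]
\label{thm:unique}
On $G$, unimodular or not, there is exactly one normalized incipient measure $\NN$. Moreover, $\nu:=\NN[\,\cdot\cap\{o\con\infty\}]$ satisfies, in the weak sense,
\begin{equation}
\label{eq:iic}
\nu=\lim_{p\downarrow p_c}\PP_p[\,\cdot\mid o\con\infty]=\lim_{p\uparrow p_c}\frac1{\chi(p)}\sum_{x\in V}\PP_p[\,\cdot\cap\{o\con x\}].
\end{equation}
\end{theorem}

This is the measure $\nu$ of the previous theorems, and~\eqref{eq:iic} identifies it as the \emph{incipient infinite cluster}. That object was constructed in the plane by Kesten~\cite{Kes} and in high dimensions in~\cite{HJ,HHH,CCHS}. Basu and Sapozhnikov~\cite{BS} constructed it under a quasi-multiplicativity hypothesis, which they verified for slabs. These constructions need estimates on critical connection probabilities, whereas we use only $\theta(p_c)=0$ and the sharpness of the phase transition.

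\subsubsection{An Inequality for Connection Probabilities}

\begin{theorem}[Convolution Inequality]
\label{thm:ineq}
Consider independent bond percolation on a finite graph, with arbitrary edge probabilities, and let $\tau_{xy}$ be the probability that $x\con y$. For all vertices $a,b$ and all vertex weights $\mu_z\ge0$,
\begin{equation}
\label{eq:ineq}
\Big(\sum_z\tau_{az}\,\mu_z\,\tau_{zb}\Big)^2\le40\,\tau_{ab}\sum_{z,z'}\tau_{az}\,\mu_z\,\tau_{zz'}\,\mu_{z'}\,\tau_{z'b}.
\end{equation}
\end{theorem}

For the Green function of a Markov chain, such an inequality is the Cauchy--Schwarz inequality for the time spent in $\mu$ on the way from $a$ to $b$. Percolation has no such clock, and we construct a substitute. The closest earlier work is that of Gladkov~\cite{Gla}, whose three-point inequality is an essential input. Other lower bounds that join connections through a set of relay points are the gluing inequality proposed by Kozma and Nitzan~\cite{KN} (see~\cite{OAI} for a proof and its history) and the high-dimensional reversed Simon--Lieb inequality of Panis and Schapira~\cite{PS}. Neither is used here.

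\subsection{Introduction to the Approach}

\begin{enumerate}[label=\textbf{Step \arabic*},leftmargin=*]
\item Proving Theorem~\ref{thm:ineq}. Explore the cluster of $a$ and delete each edge once it is revealed. When a deletion separates $z$ from $b$, give $z$ the conditional probability, just before the deletion, that $a\con z$. This weight vanishes unless $a\con b$, and its mean is exactly $\tau_{az}\tau_{zb}$. A depth-first order makes its second moments tractable.
\item Proving that there is at most one normalized incipient measure. By Step~1, all of them dominate one and the same nonzero measure, and this common part can be subtracted.
\item Proving that component-properties of the infinite cluster are tail properties. This is Step~C1 of~\cite{BK}, and we adapt its proof. The restriction of $\NN$ to such a property is then incipient, and Step~2 makes the property trivial. Thus Step~2 replaces the analysis of the ancestry chain in~\cite{BK}.
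\item Proving that the empirical measure of an invaded set is nearly incipient, except with exponentially small probability. By Step~2, it is then close to $\NN$.
\end{enumerate}

\subsection{Structure of the Paper}

Section~\ref{sec:def} fixes notation. Steps~1 and~2 are carried out in Sections~\ref{sec:ineq} and~\ref{sec:unique}. Section~\ref{sec:limit} gives a convergence criterion and constructs $\NN$. Unimodularity is needed only for Steps~3 and~4, in Sections~\ref{sec:erg} and~\ref{sec:large}. Section~\ref{sec:problems} lists open problems.

\section{Definitions}
\label{sec:def}

\subsection{Notation and Standard Facts}

Let $D$ be the degree of $G$, let $B_R$ be the ball of radius $R$ around $o$, and put $\partial B_R:=B_R\setminus B_{R-1}$. An edge \defstyle{touches} a set if it has an endpoint in it. For a set $S$ of edges, a connection \defstyle{off $S$} is one by open edges outside $S$. On $G$ we write $\tau_{xy}:=\PP[x\con y]$ and $(\tau\mu)(x):=\sum_z\tau_{xz}\mu_z$.

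Besides the Harris and BK inequalities, we use two facts about transitive graphs.
\begin{enumerate}[label=(P\arabic*)]
\item \label{P:sharp} $\chi(p)<\infty$ for $p<p_c$, and $\chi(p)\uparrow\chi(p_c)=\infty$ as $p\uparrow p_c$; see~\cite{DT}.
\item \label{P:hps} For each $p>p_c$, the invasion almost surely reaches an infinite cluster of $\{e:U(e)\le p\}$; see~\cite{HPS}.
\end{enumerate}

Condition~\ref{def:gibbs} of Definition~\ref{def:incipient} is equivalent to
\begin{equation}
\label{eq:flip}
(1-p_c)\,M[\{\omega\cup\{e\}:\omega\in A\}]=p_c\,M[A]\quad\text{for all Borel }A\subseteq\{\omega(e)=0\}.
\end{equation}
By iteration, the product structure holds for every finite set of edges. We often use that, for a finite set $W$, the event $\{W\con\infty\}$ has finite measure under $M$ and does not depend on the edges with both endpoints in $W$.

\subsection{Unimodularity}
\label{subsec:unimodular}

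In the unimodular case, normalize the Haar measure of $\Gamma$ so that every set $\{\gamma:\gamma x=y\}$ has measure $1$. For a local function $f$, put
\[
f_x(\omega):=\int_{\{\gamma:\gamma x=o\}}f(\gamma\omega)\,d\gamma,\qquad \ave(f,I):=\frac1{|I|}\sum_{x\in I}f_x(\omega).
\]
The mass transport principle says that $\sum_yF(o,y)=\sum_yF(y,o)$ for every $\Gamma$-invariant $F:V^2\to[0,\infty]$; see~\cite[Chapter~8]{LP}. Let $Q$ be an invariant measure, finite or not. Let $\varphi_x\ge0$ be an equivariant family of functions and $\Pi$ an equivariant partition of $V$ into finite sets. Sending the mass $\varphi_x/|\Pi(x)|$ from $x$ to each point of its class $\Pi(x)$ gives
\begin{equation}
\label{eq:average}
\int\varphi_o\,dQ=\int\frac1{|\Pi(o)|}\sum_{x\in\Pi(o)}\varphi_x\,dQ.
\end{equation}

\section{Step 1: The Convolution Inequality}
\label{sec:ineq}

In this section, $H$ is a finite graph and $\PP$ is any product measure on its edges. Parallel edges may be merged, so they are allowed. Let $\tau_{xyz}$ be the probability that $x,y,z$ lie in one cluster. Gladkov~\cite[Theorem~1.1]{Gla} proved that
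\begin{equation}
\label{eq:gladkov}
\tau_{xyz}^2\le8\,\tau_{xy}\,\tau_{xz}\,\tau_{yz}.
\end{equation}
This is trivial when two of the vertices coincide.

\subsection{A Depth-First Search}

Order the edges, and give each edge an independent fair coin. The \defstyle{search from $a$} keeps a stack of vertices, with repetitions allowed, which initially contains only $a$. One step goes as follows.
\begin{itemize}
\item Remove entries from the top until the top entry has an unrevealed incident edge. If the stack becomes empty, the search ends.
\item Reveal the state and the coin of the first such edge. If the edge is open, push \emph{both} of its endpoints. The coin decides which one goes on top.
\end{itemize}
Let $e_1,e_2,\ldots$ be the revealed edges and $S_t:=\{e_1,\ldots,e_t\}$, with $S_t$ constant after the search ends. Let $\cF_t$ be generated by the first $t$ steps. Let $V_t$ consist of $a$ and the endpoints of the open edges of $S_t$. The following facts are immediate from the definition.
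\begin{enumerate}[label=(S\arabic*)]
\item \label{S:fresh} $S_{t+1}$ is $\cF_t$-measurable. Given $\cF_t$, the states and coins outside $S_t$ have their original law.
\item \label{S:cluster} $a\con z$ if and only if $z$ is connected to $V_t$ off $S_t$. At the end, the revealed edges are exactly those touching $C(a)$.
\item \label{S:run} If an entry $u$ is on top at a moment when the revealed set is $S_s$, then until this entry is removed, the algorithm performs the search from $u$ in $H\setminus S_s$.
\end{enumerate}

A set $Z$ of vertices is \defstyle{separated at time $t$} if its vertices are all connected to each other off $S_t$, but not off $S_{t+1}$. There is at most one such $t$.

\begin{lemma}[Separation Identity]
\label{lem:identity}
Let $|Z|\ge2$, and let $A$ be an event on which $C(a)$ meets $Z$. Then
\[
\sum_{t\ge0}\EE\big[\PP[A\mid\cF_t]\,\ind{Z\text{ is separated at time }t}\big]=\PP[A]\;\PP[Z\text{ lies in one cluster}].
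\]
\end{lemma}

\begin{proof}
For a deterministic set $S$ of edges, let $y(S)$ be the probability that $Z$ is connected off $S$. Put $Y_t:=y(S_t)$. By~\ref{S:fresh}, $Y_t-Y_{t+1}$ is $\cF_t$-measurable and is the conditional probability of separation at time $t$. So the $t$-th term equals $\EE[1_A(Y_t-Y_{t+1})]$, and the sum equals $\EE[1_A(Y_0-Y_\infty)]$. On $A$, all edges at some vertex of $Z$ are eventually revealed, so $Y_\infty=0$.
\end{proof}

The lemma can be read as an exchange of two independent configurations along a decision tree, in the spirit of~\cite{GZ,Gla}.

\subsection{The Weights and Their Moments}

Fix a vertex $b$. For $z\ne b$, put $X_t(z):=\PP[a\con z\mid\cF_t]$, and let $T_z$ be the time at which $\{z,b\}$ is separated, with $T_z=\infty$ if there is none.

Suppose $T_z=t<\infty$. Then $e_{t+1}$ is open. Off $S_{t+1}$, its endpoints lie in different clusters, one containing $z$ and the other containing $b$. Since $e_{t+1}$ touches $C(a)$, one has $a\con b$. Define
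\[
w_z:=\begin{cases}X_{T_z}(z)&\text{if $T_z<\infty$ and the endpoint on the side of $z$ goes on top,}\\0&\text{otherwise.}\end{cases}
\]
The coin of $e_{t+1}$ is independent of $\cF_t$ and of the states of all edges. Hence, Lemma~\ref{lem:identity} gives
\begin{equation}
\label{eq:first}
\EE[w_z]=\tfrac12\,\tau_{az}\tau_{zb}.
\end{equation}

\begin{lemma}[Second Moments]
\label{lem:second}
For all $z,z'\ne b$,
\[
\EE[w_zw_{z'}]\le\tau_{azz'}\,\tau_{bzz'}+\tau_{zz'}\,(\tau_{az}\tau_{z'b}+\tau_{az'}\tau_{zb}).
\]
\end{lemma}

The proof restarts the search at the earlier of the two separations. A similar restart is used in~\cite{OAI} for a weighted count of pivotal edges.

\begin{proof}
\textbf{Splitting the later weight.}
Fix $t$ such that $e_{t+1}$ exists and is open. Let $v$ be the endpoint that goes on top and $u$ the other one. Let $K$ be the cluster of $v$ off $S_{t+1}$. By~\ref{S:run}, the algorithm next reveals exactly the remaining edges that touch $K$. It finishes doing so at a stopping time $s=s(t)$, and then performs the search from $u$ in $H\setminus S_s$. Define
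\[
\mathcal D_t:=\{e_{t+1}\text{ is open},\ z\in K,\ u\notin K\},\qquad X'_r(z'):=\PP[u\con z'\text{ off }S_s\mid\cF_r]\quad(r\ge s).
\]
The event $\mathcal D_t$ is determined at time $s$.

Suppose that $w_z>0$ and $T_z=t<T_{z'}=r<\infty$. Then $\mathcal D_t$ holds. Off $S_{t+1}$, the vertices $u,b,z'$ lie in one cluster, different from $K$. So they are still connected off $S_s$, and $\{z',b\}$ is separated during the search from $u$.

The set $V_r$ is the union of $V_t$, $K$ and the vertices found so far by the search from $u$. The vertex $z'$ cannot be connected to $K$ off $S_r$, since $z'\notin K$ and all edges touching $K$ have been revealed. Given $\cF_r$, the probability that $z'$ is connected to $V_t$ off $S_r$ is at most $X_t(z')$, because $S_r\supseteq S_t$. By~\ref{S:cluster},
\[
w_{z'}\le X_r(z')\le X_t(z')+X'_r(z').
\]
The case $T_{z'}<T_z$ is symmetric. If $T_z=T_{z'}=t$, then simply $w_zw_{z'}\le X_t(z)X_t(z')$. In all cases, the set $\{z,z',b\}$ is separated at time $\min(T_z,T_{z'})$. Therefore,
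\begin{equation}
\label{eq:split}
\EE[w_zw_{z'}]\le\sum_t\EE\big[X_t(z)X_t(z')\ind{\{z,z',b\}\text{ is separated at time }t}\big]+R(z,z')+R(z',z),
\end{equation}
where $R(z,z):=0$ and, for $z\ne z'$,
\[
R(z,z'):=\sum_t\EE\Big[X_t(z)\,1_{\mathcal D_t}\sum_rX'_r(z')\ind{T_{z'}=r}\Big].
\]
The inner sum is over the times $r$ of the search from $u$.

\medskip\noindent\textbf{The first term.}
By Harris's inequality, $X_t(z)X_t(z')\le\PP[a\con z,\,a\con z'\mid\cF_t]$. So Lemma~\ref{lem:identity} bounds the sum in~\eqref{eq:split} by $\tau_{azz'}\tau_{bzz'}$.

\medskip\noindent\textbf{The remainder.}
Condition on $\cF_s$ and apply Lemma~\ref{lem:identity} to the search from $u$ in $H\setminus S_s$, with $Z=\{z',b\}$. The conditional mean of the inner sum equals
\[
\PP[u\con z'\text{ off }S_s\mid\cF_s]\;\PP[z'\con b\text{ off }S_s\mid\cF_s],
\]
and the second factor is at most $\tau_{z'b}$. Hence,
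\[
R(z,z')\le\tau_{z'b}\sum_t\EE\big[X_t(z)\,1_{\mathcal D_t}\ind{u\con z'\text{ off }S_s}\big].
\]
On the event in the last expectation, $z$ and $z'$ are connected off $S_t$ through $e_{t+1}$. They are not connected off $S_{t+1}$, since $z\in K$ while $z'$ is connected to $u\notin K$. Thus $\{z,z'\}$ is separated at time $t$. A third use of Lemma~\ref{lem:identity} gives $R(z,z')\le\tau_{az}\tau_{zz'}\tau_{z'b}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Replace $b$ by a new vertex joined to it by an edge of probability $1$. We may then assume $\mu_b=0$. By~\eqref{eq:gladkov} and the arithmetic-geometric mean inequality,
\[
\tau_{azz'}\tau_{bzz'}\le8\,\tau_{zz'}\sqrt{\tau_{az}\tau_{z'b}\cdot\tau_{az'}\tau_{zb}}\le4\,\tau_{zz'}(\tau_{az}\tau_{z'b}+\tau_{az'}\tau_{zb}).
\]
Let $L:=\sum_{z\ne b}\mu_zw_z$. By~\eqref{eq:first} and Lemma~\ref{lem:second},
\[
\EE[L]=\frac12\sum_z\tau_{az}\mu_z\tau_{zb},\qquad\EE[L^2]\le10\sum_{z,z'}\tau_{az}\mu_z\tau_{zz'}\mu_{z'}\tau_{z'b}.
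\]
Since $L=0$ unless $a\con b$, one has $\EE[L]^2\le\tau_{ab}\,\EE[L^2]$. This is~\eqref{eq:ineq}.
\end{proof}

We will use the following consequence, which is linear in the vector $(\tau_{zb})_z$:
\begin{equation}
\label{eq:linear}
2\sum_z\tau_{az}\mu_z\tau_{zb}-\sum_{z,z'}\tau_{az}\mu_z\tau_{zz'}\mu_{z'}\tau_{z'b}\le40\,\tau_{ab}.
\end{equation}

\section{Step 2: Uniqueness of the Incipient Measure}
\label{sec:unique}

We return to the graph $G$. A \defstyle{pattern} is an event $F$ that prescribes the states of the edges of a finite set $S_F$. Given an incipient measure $M$, put
\[
\tau^F_{xy}:=\PP[x\con y\mid F],\qquad M^F:=\frac{M[\,\cdot\cap F]}{\PP[F]},\qquad h^F(x):=M^F[x\con\infty].
\]
The measures $M^F$ and $M$ have the same marginal outside $S_F$.

\subsection{The Domination Principle}

The point of the next lemma is that the constant does not depend on the pattern.

\begin{lemma}[Domination Principle]
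\label{lem:domination}
Let $\mu\ge0$ have finite support. If $\tau^F\mu\le h^F$ on the support of $\mu$, then $\tau^F\mu\le40\,h^F$ on all of $V$.
\end{lemma}

\begin{proof}
Fix $a\in V$. On the support of $\mu$ one has $h^F(z)\ge\mu_z>0$. Put $\lambda_z:=\mu_z/h^F(z)$ there and $\lambda_z:=0$ elsewhere. Take $R$ so large that $B_{R-1}$ contains $a$, the support of $\mu$ and the endpoints of $S_F$. Then $M^F$ is the product of $\PP[\,\cdot\mid F]$ on the edges inside $B_R$ and a measure $m(d\xi)$ on the other edges.

For each $\xi$, form a finite graph $H_\xi$ from $B_R$ by adding a vertex $b$ and some edges of probability $1$. Join two vertices of $\partial B_R$ if they are connected in $\xi$, and join $b$ to the vertices of $\partial B_R$ that lie in infinite clusters of $\xi$. Let $\tau^\xi$ denote connection probabilities in $H_\xi$. A vertex $z\in B_R$ is connected to $b$ in $H_\xi$ exactly when $z\con\infty$ in $G$. So,
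\[
\int\tau^\xi_{zb}\,m(d\xi)=h^F(z).
\]
For fixed $x,y\in V$, one also has $|\tau^\xi_{xy}-\tau^F_{xy}|\le\PP[x\con\partial B_R\mid F]$. This bound does not depend on $\xi$, and it tends to $0$ as $R\to\infty$ because $\theta(p_c)=0$.

Apply~\eqref{eq:linear} in $H_\xi$ with the weights $\lambda$, integrate against $m$, and let $R\to\infty$. Since $\lambda_zh^F(z)=\mu_z$, the result is
\[
40\,h^F(a)\ge2(\tau^F\mu)(a)-\sum_z\tau^F_{az}\,\lambda_z\,(\tau^F\mu)(z).
\]
By the hypothesis, the last sum is at most $(\tau^F\mu)(a)$.
\end{proof}

\subsection{A Common Minorant}

\begin{lemma}[Distant Charges]
\label{lem:charges}
For each $n$, there is a finitely supported $\mu^n\ge0$ that vanishes on $B_n$ and satisfies $\tau\mu^n\le1$ on $V$ and $(\tau\mu^n)(o)\ge\frac12$.
\end{lemma}

\begin{proof}
Since $\chi(p_c)=\infty$, there is a finite set $\Lambda$ with $m:=\sup_x\sum_{z\in\Lambda}\tau_{xz}\ge4|B_n|$. After moving $\Lambda$ by an automorphism, we may assume that $\sum_{z\in\Lambda}\tau_{oz}\ge3m/4$. Take $\mu^n:=m^{-1}1_{\Lambda\setminus B_n}$.
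\end{proof}

The measures $\rho_n:=\sum_z\mu^n_z\,\PP[\,\cdot\cap\{o\con z\}]$ have total mass in $[\frac12,1]$. Fix a subsequential weak limit $\rho$. It has mass at least $\frac12$, because $\Omega$ is compact.

\begin{proposition}[Common Minorant]
\label{prop:minorant}
Every normalized incipient measure $M$ satisfies $M[\,\cdot\cap\{o\con\infty\}]\ge\rho/40$.
\end{proposition}

\begin{proof}
Fix a pattern $F$, and let $W$ be the set of endpoints of $S_F$. An open simple path from $z$ to $z'$ either avoids $S_F$, or contains edge-disjoint paths off $S_F$ from $z$ to $W$ and from $W$ to $z'$. By the BK inequality, $\tau^F_{zz'}\le\tau_{zz'}+\sum_{x,y\in W}\tau_{zx}\tau_{yz'}$. Therefore,
\begin{equation}
\label{eq:upper}
(\tau^F\mu^n)(z)\le1+|W|\sum_{x\in W}\tau_{zx}.
\end{equation}
The right side tends to $1$ as $z\to\infty$, because $\theta(p_c)=0$.

Next, let $\mathcal E_z$ be the event that $W\con\infty$ and that the cluster of $z$ off $S_F$ is finite and meets $W$. Then
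\begin{equation}
\label{eq:lower}
h^F(z)\ge M[z\con\infty\text{ off }S_F]\ge1-M[\mathcal E_z].
\end{equation}
Each configuration lies in $\mathcal E_z$ for only finitely many $z$, and $M[W\con\infty]<\infty$. By dominated convergence, $M[\mathcal E_z]\to0$ as $z\to\infty$.

Fix $0<c<1$. By~\eqref{eq:upper} and~\eqref{eq:lower}, the weights $c\mu^n$ satisfy the hypothesis of Lemma~\ref{lem:domination} for all large $n$. For such $n$,
\[
c\,\rho_n[F]=c\,\PP[F]\,(\tau^F\mu^n)(o)\le40\,\PP[F]\,h^F(o)=40\,M[F\cap\{o\con\infty\}].
\]
Let $n\to\infty$ along the subsequence, and then let $c\to1$. An inequality between finite measures that holds for all patterns holds for all Borel sets.
\end{proof}

\subsection{Proof of Uniqueness}

The last argument is Doeblin's: subtract the common part and repeat.

\begin{proposition}
\label{prop:unique}
There is at most one normalized incipient measure.
\end{proposition}

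\begin{proof}
Suppose that the set $\mathcal M$ of such measures is nonempty. The largest measure dominated by all of its elements is
\[
M_*[A]:=\inf\sum_iM_i[A_i],
\]
where the infimum is over all countable Borel partitions $(A_i)_i$ of $A$ and all choices of $M_i\in\mathcal M$. This formula shows that $M_*$ inherits~\eqref{eq:flip}, so $M_*$ is incipient. Automorphisms permute $\mathcal M$, so they preserve $M_*$. Hence $h_{M_*}$ is a constant $c\le1$. By Proposition~\ref{prop:minorant}, $M_*\ge\rho/40$, and so $c>0$.

For $M\in\mathcal M$, define $M-M_*$ by subtracting on each event $\{B_R\con\infty\}$, where both measures are finite. This is an incipient measure with $h\equiv1-c$. If $c<1$, then $(M-M_*)/(1-c)$ lies in $\mathcal M$ and therefore dominates $M_*$. So every $M\in\mathcal M$ dominates $(2-c)M_*$, contrary to the maximality of $M_*$. Thus $c=1$, and $M=M_*$ for every $M\in\mathcal M$.
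\end{proof}

\section{Convergence to the Incipient Measure}
\label{sec:limit}

\subsection{A Convergence Criterion}

Let $\mathcal X$ be the space of pairs $(\omega,I)$, where $\omega\in\Omega$ and $\emptyset\ne I\subseteq V$, with the product topology. For finite $W\subseteq V$, the set $\mathcal X_W:=\{I\cap W\ne\emptyset\}$ is compact and open.

\begin{lemma}[Convergence Criterion]
\label{lem:criterion}
Let $(M_n)_n$ be measures on $\mathcal X$ such that:
\begin{enumerate}[label=(\alph*)]
\item \label{c:norm} $M_n[z\in I]=1$ for all $z$ and $n$.
\item \label{c:gibbs} $\int_{\mathcal X_W}(\omega(e)-p_c)f(\omega)\,dM_n\to0$ for every finite $W$, every edge $e$ with both endpoints in $W$, and every local $f$ that does not depend on $\omega(e)$.
\item \label{c:in} $M_n[z\in I,\ |C(z)|\le k]\to0$ for all $z$ and $k$.
\item \label{c:out} $\lim_k\limsup_nM_n[z\in I,\ y\notin I,\ |C(y)|>k]=0$ for all $y$ and $z$.
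\end{enumerate}
Then the normalized incipient measure $\NN$ exists, and for all local $f$ and finite $W$,
\[
\int_{\mathcal X_W}f\,dM_n\longrightarrow\int_{\{W\con\infty\}}f\,d\NN.
\]
\end{lemma}

\begin{proof}
One has $M_n[\mathcal X_W]\le|W|$. By a diagonal argument, every subsequence has a further subsequence that converges weakly, on each $\mathcal X_W$, to a measure $\bar M$. The events in~\ref{c:norm}, \ref{c:in} and~\ref{c:out} are compact and open, so their measures converge. By~\ref{c:in} and~\ref{c:out}, $I$ is the union of the infinite clusters of $\omega$, $\bar M$-almost everywhere.

Let $M$ be the marginal of $\bar M$ on $\Omega$. It is carried by the configurations with an infinite cluster, and $h_M\equiv1$. By~\ref{c:gibbs}, the restriction of $M$ to $\{W\con\infty\}$ satisfies~\eqref{eq:flip} for the edges inside $W$. Letting $W\uparrow V$ shows that $M$ is incipient. By Proposition~\ref{prop:unique}, $M$ does not depend on the subsequence.
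\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
For $p_n\downarrow p_c$, let $M_n$ be $\theta(p_n)^{-1}$ times the law under $\PP_{p_n}$ of $(\omega,I)$, where $I$ is the union of the infinite clusters. For $p_n\uparrow p_c$, let $M_n$ be $\chi(p_n)^{-1}$ times the sum over $x\in V$ of the laws under $\PP_{p_n}$ of $(\omega,C(x))$. We check the conditions of Lemma~\ref{lem:criterion} in both cases.

Condition~\ref{c:norm} is clear. In~\ref{c:gibbs}, the event $I\cap W\ne\emptyset$ does not depend on $\omega(e)$, so the integral is at most $|p_n-p_c|\,\|f\|_\infty|W|$ in absolute value. The quantity in~\ref{c:in} is $0$ in the first case. In the second it is at most $k/\chi(p_n)$, which tends to $0$ by~\ref{P:sharp}. In~\ref{c:out}, the vertices $y$ and $z$ lie in different clusters, so the BK inequality gives the bound $\PP_{p_n}[|C(o)|>k]$. This converges to $\PP[|C(o)|>k]$, which tends to $0$ as $k\to\infty$.

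So $\NN$ exists, and the case $W=\{o\}$ of the lemma gives~\eqref{eq:iic}. Uniqueness is Proposition~\ref{prop:unique}.
\end{proof}

By uniqueness, $\NN$ is invariant under all automorphisms of $G$.

\subsection{One-Endedness}

\begin{lemma}[One-Endedness]
\label{lem:end}
For $\NN$-almost every $\omega$, there is exactly one infinite cluster and it has one end. For each of its vertices $x$, infinitely many edges are pivotal for $x\con\infty$.
\end{lemma}

\begin{proof}
For $r<R$, let $\mathcal T_{r,R}$ be the event that two edge-disjoint open paths join $B_r$ to $\partial B_R$ inside $B_R$. Suppose that it occurs, and that there is an infinite open simple path $\pi$ from $B_r$. If $\pi$ meets the two paths, consider its last vertex on their union, and name the paths so that this vertex lies on the second one. Follow the second path up to this vertex and $\pi$ afterwards. Whether or not $\pi$ meets them, we obtain a connection from $B_r$ to infinity that is edge-disjoint from the first path. By the BK inequality,
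\[
\PP_p[\mathcal T_{r,R},\ B_r\con\infty]\le\PP_p[B_r\con\partial B_R]\;|B_r|\,\theta(p).
\]
Divide by $\theta(p)$ and let $p\downarrow p_c$, using Lemma~\ref{lem:criterion}. This gives
\[
\NN[\mathcal T_{r,R},\ B_r\con\infty]\le|B_r|\,\PP[B_r\con\partial B_R]\xrightarrow[R\to\infty]{}0.
\]
Hence, almost everywhere, there are no two edge-disjoint infinite open paths. This proves the first claim. Moreover, by Menger's theorem, every ball that meets the infinite cluster is cut off from infinity by closing a single edge, and this edge has an endpoint outside the ball. This proves the second claim.
\end{proof}

\section{Step 3: Triviality of Component-Properties}
\label{sec:erg}

From now on we are in the unimodular case. The next proof follows the averaging argument for Step~C1 in~\cite{BK}.

\begin{lemma}[Invariant Properties are Tail]
\label{lem:tail}
Let $g:\Omega\to\{0,1\}$ be Borel and $\Gamma$-invariant. For every edge $e$, one has $g(\omega\cup\{e\})=g(\omega)$ for $\NN$-almost every $\omega$.
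\end{lemma}

\begin{proof}
By invariance, it suffices to prove this under $\nu$. Write $\omega':=\omega\cup\{e\}$. By~\eqref{eq:flip}, if $\omega$ has law $\nu$, then the law of $\omega'$ is at most $\nu/p_c$.

Given $\epsilon>0$, choose a local $f$ with $\int|g-f|\,d\nu<\epsilon$. The stabilizer of $o$ preserves $g$ and $\nu$, so $\int|g-f_o|\,d\nu<\epsilon$ as well. Let $(\eta_q)_{q<1}$ be monotonically coupled Bernoulli($q$) percolations, independent of $\omega$. Let $C_q(\omega)$ be the cluster of $o$ in $\omega\cap\eta_q$. By Lemma~\ref{lem:end}, all clusters of $\omega\cap\eta_q$ are finite. Also, $C_q(\omega)$ increases to $C(o)$ as $q\uparrow1$. Put $f^q(\omega):=\ave(f,C_q(\omega))$. Applying~\eqref{eq:average} to $\varphi_x:=|g-f_x|\ind{x\con\infty}$ gives
\[
\EE_\nu|g(\omega)-f^q(\omega)|<\epsilon,\qquad\text{and hence}\qquad\EE_\nu|g(\omega')-f^q(\omega')|<\epsilon/p_c.
\]
For $q$ close enough to $1$, each endpoint of $e$ lies either in $C_q(\omega)$ or in a finite cluster of $\omega$. So $C_q(\omega')\setminus C_q(\omega)$ stays within a fixed finite set. Moreover, $f_x(\omega')=f_x(\omega)$ for all but finitely many $x$, and $|C_q(\omega)|\to\infty$. Thus $f^q(\omega')-f^q(\omega)\to0$ almost surely. By bounded convergence, $\nu[g(\omega')\ne g(\omega)]\le\epsilon(1+1/p_c)$.
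\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{main:erg}]
One-endedness is Lemma~\ref{lem:end}. For an invariant $\varphi\ge0$, the mass transport principle applies to
\[
F(x,y):=\int\varphi(\omega,x,y)\ind{x\con y\con\infty}\,d\NN.
\]
This shows that $C(o)$ is unimodular under $\nu$.

Let $A$ be a component-property with $\nu[A]>0$. Let $g$ be the indicator that the infinite cluster has the property $A$. By Lemma~\ref{lem:tail}, the measure $g\NN$ satisfies~\eqref{eq:flip}, and by invariance, $h_{g\NN}\equiv\nu[A]$. So Proposition~\ref{prop:unique} gives $g\NN=\nu[A]\,\NN$. Since $g$ takes only the values $0$ and $1$, this forces $\nu[A]=1$.
\end{proof}

\section{Step 4: Large Clusters and Invasion Percolation}
\label{sec:large}

If $|C(o)|=n$, then $I_n=C(o)$. So both models can be handled through the invasion.

\subsection{Empirical Measures}

For a configuration $\omega$ and a finite nonempty set $J\subseteq V$, define a measure on $\mathcal X$ by
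\[
M_{\omega,J}:=\frac1{|J|}\int_\Gamma\delta_{(\gamma\omega,\gamma J)}\,d\gamma.
\]
It satisfies condition~\ref{c:norm} of Lemma~\ref{lem:criterion}, and $\int_{\mathcal X_{\{o\}}}f\,dM_{\omega,J}=\ave(f,J)$. Define the \defstyle{defect} of $(\omega,J)$ by
\[
\Delta(\omega,J):=\frac{\#\{\text{clusters that meet }J\}+\#\{\text{open edges that leave }J\}}{|J|}.
\]
A \defstyle{test} is a function of $(\omega,J)$ of one of the following two kinds. There are countably many tests.
\begin{itemize}
\item The absolute value of the integral in condition~\ref{c:gibbs} against $M_{\omega,J}$, where $f$ is the indicator of a pattern not involving $e$.
\item For $r,k\ge1$, the positive part of $|J|^{-1}N_{r,k}-|B_r|\,\PP[|C(o)|>k]$. Here, $N_{r,k}$ counts the vertices $y\notin J$ within distance $r$ of $J$ whose cluster in the graph induced on $V\setminus J$ has more than $k$ vertices.
\end{itemize}

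\begin{lemma}[Finitely Many Tests Suffice]
\label{lem:tests}
For every local $f$ and every $\epsilon>0$, there are $\delta>0$ and finitely many tests with the following property. If the defect and these tests are all at most $\delta$ at $(\omega,J)$, then $|\ave(f,J)-\nu(f)|\le\epsilon$.
\end{lemma}

\begin{proof}
Otherwise, there is a sequence $(\omega_n,J_n)$ that violates the conclusion and along which the defect and every test tend to $0$. We check that $M_n:=M_{\omega_n,J_n}$ satisfies the conditions of Lemma~\ref{lem:criterion}, which gives a contradiction.

Condition~\ref{c:gibbs} follows from the tests of the first kind, by linearity. The quantity in~\ref{c:in} is at most $k\Delta$. For~\ref{c:out}, let $r$ be the distance between $y$ and $z$. The quantity in~\ref{c:out} is at most $|J_n|^{-1}$ times the number of vertices $y'\notin J_n$ within distance $r$ of $J_n$ with $|C(y')|>k$. If such a $y'$ is not counted by $N_{r,k}$, then its cluster in $V\setminus J_n$ has at most $k$ vertices and contains an endpoint of an open edge leaving $J_n$. So the quantity is at most $|J_n|^{-1}N_{r,k}+k\Delta$. Its limit superior is at most $|B_r|\,\PP[|C(o)|>k]$, which tends to $0$ as $k\to\infty$.
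\end{proof}

The martingale in the next proof is a local version of the one of Aizenman, Kesten and Newman~\cite{AKN}.

\begin{lemma}[The Invasion Passes the Tests]
\label{lem:pass}
For every test $\psi$ and every $\delta>0$, there are $c,C>0$ such that $\PP[\psi(\omega,I_n)>\delta]\le Ce^{-cn}$ for all $n$.
\end{lemma}

\begin{proof}
Consider a test of the first kind, given by $W$, $e$ and $f$. Let $W^+\supseteq W$ be a finite set containing the endpoints of the edges on which $f$ depends. In the integral over $\Gamma$, the integrand depends on $\gamma$ only through the restriction $\sigma$ of $\gamma^{-1}$ to $W^+$. Each such $\sigma$ corresponds to a set of the same Haar measure $\kappa\le1$. Therefore,
\[
\psi(\omega,I_n)=\frac\kappa n\Big|\sum_\sigma(\omega(\sigma e)-p_c)\,f_\sigma(\omega)\,\ind{\sigma W\cap I_n\ne\emptyset}\Big|,
\]
where $f_\sigma\in\{0,1\}$ depends only on the edges inside $\sigma W^+$ other than $\sigma e$. Each vertex lies in $\sigma W^+$ for a bounded number of maps $\sigma$. So these maps can be split into finitely many classes, in each of which the sets $\sigma W^+$ are pairwise disjoint.

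Fix a class, and condition on all labels except those of the edges $\sigma e$ with $\sigma$ in the class. This determines $f_\sigma$ for all $\sigma$ in the class. Reveal $U(\sigma e)$ at the moment when the invasion first meets $\sigma W$. This is enough to run the invasion, which looks only at edges touching the invaded set. At each step, at most one set $\sigma W$ of the class is met for the first time. So the sum over the class is a martingale in $n$ with increments bounded by $1$, and Azuma's inequality applies.

Now consider a test of the second kind. Given $I_n$, the labels of the edges not touching $I_n$ are i.i.d.\ uniform. So $N_{r,k}$ is a sum of at most $n|B_r|$ indicators, each with conditional mean at most $\PP[|C(o)|>k]$. The indicator attached to $y$ depends only on the edges in the ball of radius $k$ around $y$. Split $V$ into finitely many classes, in each of which all distances exceed $2k$, and apply Hoeffding's inequality to each class.
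\end{proof}

By Lemmas~\ref{lem:tests} and~\ref{lem:pass}, for every local $f$ and every $\epsilon>0$, there are $\delta,c,C>0$ such that
\begin{equation}
\label{eq:concentration}
\PP\big[\Delta(\omega,I_n)\le\delta,\ |\ave(f,I_n)-\nu(f)|>\epsilon\big]\le Ce^{-cn}\quad\text{for all }n.
\end{equation}

\subsection{Proof of Indistinguishability for Critical Clusters}

\begin{proof}[Proof of Theorem~\ref{thm:lln}]
On $\{|C(o)|=m\}$, one has $I_m=C(o)$ and $\Delta(\omega,I_m)=1/m$. For $n\ge1/\delta$, sum~\eqref{eq:concentration} over all $m\ge n$. Smaller values of $n$ are covered by enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{main:conv}]
Let $f$ be local with values in $[0,1]$. The stabilizer of $o$ preserves $A_n$, so $\EE[f1_{A_n}]=\EE[f_o1_{A_n}]$. Since $A_n$ is a component-property, \eqref{eq:average} for the partition into clusters shows that this equals $\EE[\ave(f,C(o))1_{A_n}]$. By Theorem~\ref{thm:lln},
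\[
\big|\EE[f\mid A_n]-\nu(f)\big|\le\epsilon+Ce^{-cn}/\PP[A_n].
\]
The last term tends to $0$, and $\epsilon$ is arbitrary.
\end{proof}

\subsection{The Defect of the Invasion}

\begin{proof}[Proof of Theorem~\ref{thm:invasion}]
Local functions are spanned by the countably many indicators of patterns. By~\eqref{eq:concentration} and the Borel--Cantelli lemma, it is enough to show that $\Delta(\omega,I_n)\to0$ almost surely. The argument is of the kind introduced in~\cite{CCN}.

Fix $0<p<p_c<p'<1$. The labels of the edges touching the invasion, listed in order of appearance, are i.i.d.\ uniform, and at most $Dn$ edges touch $I_n$. By the strong law of large numbers,
\begin{equation}
\label{eq:window}
\#\{e\text{ touching }I_n:\ p<U(e)\le p'\}\le(p'-p)Dn+o(n)\quad\text{a.s.}
\end{equation}

\noindent\textbf{Clusters that meet $I_n$.}
Their number is at most $1$ plus the number of edges chosen so far whose label exceeds $p_c$. By~\ref{P:hps}, only finitely many chosen edges have a label exceeding $p'$. The others are counted in~\eqref{eq:window}.

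\medskip\noindent\textbf{Open edges that leave $I_n$.}
By~\eqref{eq:window}, it remains to count those with label at most $p$. Call the clusters of $\{e:U(e)\le p\}$ the $p$-clusters. Having entered a $p$-cluster, the invasion exhausts it before entering another one. So the edges in question all belong to the $p$-cluster of the last vertex added to $I_n$.

Suppose that the $j$-th vertex is the first to be invaded in its $p$-cluster. Then this cluster consists of edges not touching $I_{j-1}$, and their labels are i.i.d.\ uniform given the past. Hence, the probability of entering at time $j$ a $p$-cluster with more than $\epsilon j$ vertices is at most $\PP_p[|C(o)|>\epsilon j]$. This is summable in $j$ by~\ref{P:sharp}. By the Borel--Cantelli lemma, the $p$-cluster of the $n$-th vertex has $o(n)$ vertices, and hence $o(n)$ edges.

\medskip
Altogether, $\limsup_n\Delta(\omega,I_n)\le2D(p'-p)$ almost surely. Let $p$ and $p'$ tend to $p_c$.
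\end{proof}

\section{Problems}
\label{sec:problems}

\begin{problem}[Lyons, Peres and Schramm~\cite{LPS}]
\label{prob:wmsf}
Are the trees of the WMSF indistinguishable on every unimodular transitive graph?
\end{problem}

For the free forest, when it differs from the wired one, see~\cite{Tim}. Theorem~\ref{thm:invasion} is not enough for the wired forest, because it sees only the bulk of the invaded set. A tail property of a tree could be carried by a vanishing fraction of the invaded vertices, such as the path to infinity.

\begin{problem}
On $\mathbb Z^d$, is every incipient measure a multiple of $\NN$? Equivalently, is $h_M$ always constant?
\end{problem}

By Lemma~\ref{lem:end}, contracting the infinite cluster between its cut edges gives a one-ended tree, which has level-sets in the sense of~\cite{BK}.

\begin{problem}
Under $\nu$, when are these level-sets indistinguishable?
\end{problem}

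Theorem~\ref{thm:ineq} and Lemma~\ref{lem:domination} do not use transitivity, but Lemma~\ref{lem:charges} and the normalization $h_M\equiv1$ do.

\begin{problem}
Which unimodular random graphs satisfy an analogue of Theorem~\ref{thm:main}?
\end{problem}

\end{document}
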